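\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\DimP}{\mathrm{Dim(P)}}
\newcommand{\eps}{\varepsilon}

\title{An $\Omega(1/\eps)$ Iteration Lower Bound for the Wasserstein Barycenter Problem and for Box-Simplex Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
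\maketitle

\begin{abstract}
The Halpern--Peaceman--Rachford (HPR) algorithm and the area-convexity method solve the fixed-support Wasserstein barycenter problem (WBP) to accuracy $\eps$ in about $1/\eps$ iterations. We ask whether any acceleration technique can do better, and prove three unconditional lower bounds for randomized algorithms. When the barycenter support is divided among processors, $\Omega(1/\eps)$ sweeps over the cost matrices are necessary, even if local computation is free and the messages are polynomially larger than those of HPR. This is optimal up to a logarithm. When each processor holds one sample distribution, $\eps^{-\Omega(1)}$ sweeps are necessary unless the messages are almost as large as a cost matrix. Finally, we determine the matrix-vector complexity of box-simplex games, the class of linear programs for which area convexity was designed. Every algorithm needs $\Omega(1/\eps)$ products, already in dimension polynomial in $1/\eps$ and with exact real arithmetic. This matches the known upper bound up to a logarithm. It also shows that the recent $\widetilde O(\eps^{-2/3})$ algorithms for other matrix games have no counterpart for box-simplex games.
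\end{abstract}

\section{Introduction}

The Wasserstein barycenter \citep{agueh} averages probability distributions while respecting the geometry of the underlying space. It is a standard tool in imaging, statistics and machine learning \citep{peyre}. When all supports are finite and prescribed, computing it is a linear programming (LP) problem \citep{anderes}, which we call the WBP. With $m$ barycenter points and $T$ sample distributions having $m_1,\dots,m_T$ atoms, this LP has $\DimP=m\sum_t m_t+m$ variables. In general it is not a minimum-cost flow problem \citep{lin}. Large instances are solved by iterative methods that go through the cost matrices a few times per iteration.

One family of such methods is based on entropy. The iterative Bregman projection (IBP) method \citep{benamou} takes $\widetilde O(1/\eps^2)$ iterations \citep{kroshnin}. \citet{dvinskikh} reduced the count to $\widetilde O(1/\eps)$ with the area-convexity technique of \citet{sherman}, which applies to all box-simplex games. A second family applies operator splitting to the unregularized LP \citep{yang}. In this family, \citet{zhang} showed that the HPR algorithm takes $O(1/\eps)$ iterations, each of cost $O(\DimP)$. They asked whether another acceleration technique could improve on the resulting bound $O(\DimP/\eps)$. Since each iteration already costs no more than reading the data, a better method of this kind must take fewer iterations. Table~\ref{tab:wbp} compares the known iteration counts with our lower bounds.

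\begin{table}[ht]
\centering\small
\begin{tabular}{lll}
\toprule
Result & Type & Sweeps over the data\\
\midrule
IBP \citep{kroshnin} & upper bound & $\widetilde O(1/\eps^2)$\\
Area convexity \citep{dvinskikh} & upper bound & $\widetilde O(1/\eps)$\\
HPR \citep{zhang} & upper bound & $O(D/\eps)$\\
\midrule
Theorem~\ref{thm:support} (data divided by barycenter points) & lower bound & $\Omega(1/\eps)$\\
Corollary~\ref{cor:sample} (data divided by sample distributions) & lower bound & $\eps^{-\Omega(1)}$\\
\bottomrule
\end{tabular}
\caption{Iteration complexity of the WBP with costs in $[0,1]$. The constant $D$ depends on the distance from the initial point to the solution set.}
\label{tab:wbp}
\end{table}

There was reason to hope for an improvement. For matrix games over simplices, the bound of $\widetilde O(1/\eps)$ matrix-vector products \citep{nem04} stood for two decades. It was then beaten by \citet{kos25}, and \citet{kos26} reached $\widetilde O(\eps^{-2/3})$ for $\ell_1$-$\ell_1$ and $\ell_2$-$\ell_1$ games. The latter bound nearly matches the lower bounds of \citet{kornowski} for deterministic algorithms. The classical $\Omega(1/\eps)$ lower bounds \citep{nem92,ouyang} do not exclude the same improvement for box-simplex games. They hide a path by a rotation, and a rotation preserves the spectral norm but not the absolute row sums that normalize such a game. Nor do they apply to the WBP, whose constraint matrix is known in advance. To our knowledge, no matching lower bound was known for either problem; see Table~\ref{tab:games}.

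\begin{table}[ht]
\centering\small
\begin{tabular}{lll}
\toprule
Game & Upper bound & Lower bound\\
\midrule
$\ell_1$-$\ell_1$, $\ell_2$-$\ell_1$ & $\widetilde O(\eps^{-2/3})$ \citep{kos26} & $\widetilde\Omega(\eps^{-2/3})$, deterministic\\
 & & \citep{kornowski}\\
box-simplex & $O(\eps^{-1}\log k)$ \citep{jt} & $\Omega(\eps^{-1})$, randomized (Theorem~\ref{thm:game})\\
\bottomrule
\end{tabular}
\caption{Matrix-vector products needed for normalized games. Here $k$ is the dimension of the simplex.}
\label{tab:games}
\end{table}

The number of passes over the data has also been studied for streaming algorithms. There, $\widetilde O(1/\eps)$ passes suffice for box-simplex games and bipartite matching \citep{ajjst}. For matching, a conditional lower bound of order $\log(1/\eps)$ is known \citep{assadi23}. \citet{ack} proved polynomial pass lower bounds for exact minimum cuts with exponentially large weights, and \citet{akz} bounded the passes needed to solve low-dimensional LPs exactly. These exact lower bounds do not give a polynomial dependence on $1/\eps$.

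Our three proofs share one plan. We hide a sequence of $L$ pointers so that each iteration reveals at most one more of them. We then build an LP whose value depends on the last pointer. The LP must carry a signal along the sequence without amplifying errors. They then only add up, and accuracy of order $1/L$ is enough to read off the last pointer. The hardest case is that of matrix-vector products, because one product returns a real number for every row. We store each pointer in a single row, written as a sum of many sparse words from a public list. The LP can decode such a row, but a few linear measurements of it reveal almost nothing.

Several ingredients are borrowed. The chain lemma of Section~\ref{sec:chain} is a form of round elimination for pointer chasing \citep{nw,yehudayoff}. Chains of nearly orthogonal vectors go back to \citet{nem94}. Section~\ref{sec:sample} uses a many-player version of the hidden pointer chasing of \citet{ack}, analyzed in the manner of \citet{bjks}. Section~\ref{sec:game} uses Gaussian likelihood ratios for adaptive products \citep{simchowitz}, a soft-covering argument \citep{han}, and Lindeberg's replacement method.

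Our contributions are the following.
\begin{enumerate}
\item When the barycenter support is divided among processors, the WBP requires $\Omega(1/\eps)$ sweeps, even if the messages have size any fixed polynomial in $\sum_t m_t$ (Theorem~\ref{thm:support}). HPR exchanges only $O(\sum_t m_t)$ numbers. The bound is tight up to a logarithm.
\item When each processor holds one sample distribution, messages of $m^{2-\delta}$ bits force $\eps^{-\Omega(\delta)}$ sweeps (Theorem~\ref{thm:sample} and Corollary~\ref{cor:sample}). So no such method converges in a polylogarithmic number of iterations.
\item Box-simplex games require $\Omega(1/\eps)$ matrix-vector products (Theorem~\ref{thm:game}). Thus area convexity is optimal up to a logarithm, among all randomized algorithms, for normalized LPs and for $\ell_\infty$ regression.
\end{enumerate}
These are bounds on iterations, not on flops. They answer the question of \citet{zhang} for methods that work in sweeps. They do not restrict sequential algorithms that touch a small part of the data in each step.

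\paragraph{Organization.}
Section~\ref{sec:prelim} defines the problems and the models of computation. Section~\ref{sec:chain} proves the chain lemma. Section~\ref{sec:wbp} applies it to the WBP, and Section~\ref{sec:game} to box-simplex games. Section~\ref{sec:concl} lists what remains open.

\paragraph{Notation.}
We write $[n]=\{1,\dots,n\}$ and $z_+=\max(z,0)$. The probability simplex in $\R^n$ is $\Delta_n$, the all-ones vector is $\one$, and the $p$-th unit vector is $e_p$. The norm $\|\cdot\|$ is the Euclidean or Frobenius norm, and $|A|$ is the entrywise absolute value of $A$. The total variation distance is $\TV(P,Q)=\sup_F|P(F)-Q(F)|$. It bounds the difference between the expectations of any $[0,1]$-valued function, and it equals $\E_Q(1-\Lambda)_+$ if $P$ has density $\Lambda$ with respect to $Q$. Entropy $\mathrm H$ and mutual information $\mathrm I$ are measured in nats. For independent $Z_1,\dots,Z_n$ and discrete $\tau$ we use $\sum_i \mathrm I(Z_i;\tau)\le \mathrm H(\tau)$. Algorithms are assumed to be measurable.

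\section{Preliminaries}\label{sec:prelim}

We first state the two problems. We then define sweeps and record the upper bounds that our results match.

\subsection{Wasserstein Barycenter Problem}

An instance consists of distributions $a^t\in\Delta_{m_t}$ and cost matrices $C^t\in[0,1]^{m\times m_t}$ for $t\in[T]$, and weights $\omega\in\Delta_T$. We call the row indices \emph{points} and the column indices \emph{atoms}. The WBP is
\begin{equation}\label{eq:wbp}
\OPT=\min_{a\in\Delta_m}\sum_{t=1}^T\omega_tW_t(a),\qquad
W_t(a)=\min\{\langle C^t,X\rangle : X\one=a,\ X^\top\one=a^t,\ X\ge0\}.
\end{equation}
Our hard instances have $\omega_t=1/T$ and costs in $\{0,1\}$. An atom $j$ is \emph{free} for a point $i$ in distribution $t$ if $C^t_{ij}=0$. Suppose that a set $J$ of atoms contains all the free atoms of a set $I$ of points. Any mass sent from $I$ to the complement of $J$ pays cost $1$, so
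\begin{equation}\label{eq:hall}
a(I)\le a^t(J)+W_t(a).
\end{equation}

An algorithm is \emph{$\eps$-accurate} on a family of instances if, on each of them, it outputs the optimal value to within $\eps$ with probability at least $2/3$. A nearly optimal solution yields such an estimate after one evaluation of the objective. Our bounds therefore apply to finding solutions as well.

\subsection{Box-Simplex Games}

Let $A\in\R^{k\times n}$ have rows of $\ell_1$ norm at most $1$, and let $b\in\R^k$ and $h\in\R^n$. The box-simplex game is
\begin{equation}\label{eq:game}
\val=\min_{x\in[-1,1]^n}\ \max_{y\in\Delta_k}\ \langle y,Ax-b\rangle+\langle h,x\rangle .
\end{equation}
For $h=0$, this is the smallest possible maximum violation of the system $Ax\le b$ over the cube. An algorithm knows $b$ and $h$. A \emph{query} is a pair $(x,y)\in\R^n\times\R^k$, and its answer consists of the exact vectors $Ax$, $A^\top y$, $|A|x$ and $|A|^\top y$. We include $|A|$ because the area-convexity method uses it. Computation between queries is free.

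\begin{theorem}[{\citealp[Theorem~1]{jt}}]\label{thm:jt}
A deterministic algorithm finds a pair $(x,y)$ with duality gap at most $\eps$ for \eqref{eq:game} using $O(\eps^{-1}\log k)$ queries.
\end{theorem}

\subsection{Algorithms That Work in Sweeps}

\begin{definition}
The entries of $C^1,\dots,C^T$ are divided among processors, and all other data are public. In a \emph{sweep}, the processors speak once each, in a fixed order. Each broadcasts a message of $S$ bits. The message is an arbitrary function of the processor's entries, of all earlier messages, and of shared random bits. The output is a function of the messages and the random bits.

In the \emph{support layout}, each processor holds the rows of all $T$ matrices for a group of points. In the \emph{sample layout}, processor $t$ holds $C^t$.
\end{definition}

Local memory and local computation are unlimited. The model includes synchronous distributed algorithms. It also includes streaming algorithms with $S$ bits of memory, for which a pass is a sweep. The sample layout is the usual setting of distributed barycenter computation \citep{uribe}. The next proposition places the known methods in this model.

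\begin{proposition}\label{prop:upper}
In exact arithmetic, the following hold in both layouts.
\begin{enumerate}
\item An iteration of the HPR algorithm of \citet{zhang} takes $O(1)$ sweeps.
\item The WBP has a deterministic $\eps$-accurate algorithm with $O(\eps^{-1}\log\DimP)$ sweeps.
\end{enumerate}
In both statements a message consists of $O(\sum_t m_t)$ numbers in the support layout and of $O(m)$ numbers in the sample layout.
\end{proposition}

\begin{proof}
See Appendix~\ref{app:upper}.
\end{proof}

When we call a bound tight, we count a number as a word of polylogarithmically many bits, as is customary. The lower bounds tolerate polynomially long words.

\section{A Chain Lemma}\label{sec:chain}

Fix an integer $L\ge2$ and an even integer $N$. A \emph{link} has a random \emph{content} $Z$. The content has a \emph{null} law $\nu$ and, for each $(p,q)\in[N]^2$, a \emph{planted} law $\nu_{p,q}$. One should think of $\nu_{p,q}$ as storing a pointer from $p$ to $q$. The link accepts \emph{requests} from a specified class of functions of $Z$, and it answers with their values. A \emph{strategy} is a deterministic rule that chooses at most $L$ requests, each depending on the earlier answers. Its \emph{transcript} $\tau$ is the list of requests and answers.

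\begin{definition}\label{def:opaque}
A link is \emph{$\zeta$-opaque} if there are functions $\Lambda_{p,q}$ of the transcript such that, for every strategy:
\begin{enumerate}
\item[(O1)] the law of $\tau$ under $\nu_{p,q}$ has density $\Lambda_{p,q}$ with respect to its law under $\nu$;
\item[(O2)] $N^{-2}\sum_{p,q}\E_\nu(1-\Lambda_{p,q}(\tau))_+\le\zeta$.
\end{enumerate}
\end{definition}

Condition (O2) bounds the average total variation distance between planted and null transcripts. Suppose that $Z$ is finite-valued and $\nu$ has full support. Then (O1) holds with $\Lambda_{p,q}(\tau)=\nu_{p,q}(K_\tau)/\nu(K_\tau)$, where $K_\tau$ is the set of contents consistent with $\tau$.

A \emph{chain} consists of $L$ copies of a link. Put $p_1=1$, and let $p_2,\dots,p_{L+1}$ be independent and uniform on $[N]$. Given these pointers, the contents $Z^\ell\sim\nu_{p_\ell,p_{\ell+1}}$, $\ell\in[L]$, are independent. In a \emph{round}, an algorithm sends one request to each of the links $L,L-1,\dots,1$, in this order. Each request may depend on all earlier answers.

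\begin{lemma}\label{lem:chain}
If the link is $\zeta$-opaque, then after $L-1$ rounds no randomized algorithm guesses the parity of $p_{L+1}$ with probability greater than $1/2+L\zeta$.
\end{lemma}

\begin{proof}
By fixing the random bits we may assume that the algorithm is deterministic. For $0\le j\le L$, let $\PP_j$ be the experiment in which links $1,\dots,j$ are planted as above and the other links are null. The true experiment is $\PP_L$. For $j\in[L]$, let $V_j$ consist of all the pointers, all the contents except $Z^j$, and the record of the first $j-1$ rounds. Let $\delta_j$ be the total variation distance between the laws of $V_j$ under $\PP_j$ and $\PP_{j-1}$.

The pointers and the contents other than $Z^j$ have the same law in these two experiments. Once they are fixed, the algorithm is a strategy for link $j$. Its transcript $\tau_j$ over the first $j-1$ rounds then carries the same information as the record of those rounds. By (O1),
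\[
\delta_j=\E_{j-1}\phi_j,\qquad\text{where}\quad\phi_j=\bigl(1-\Lambda_{p_j,p_{j+1}}(\tau_j)\bigr)_+\in[0,1].
\]
Clearly $\delta_1=0$. Let $j\ge2$. In round $j-1$, link $j$ answers before link $j-1$ is consulted. Hence $\tau_j$ is determined by the record of the first $j-2$ rounds together with $Z^j,\dots,Z^L$. So $\phi_j$ is a function of $V_{j-1}$, and
\[
\delta_j\le\E_{j-2}\phi_j+\delta_{j-1}.
\]
Under $\PP_{j-2}$, the pair $(p_j,p_{j+1})$ is uniform and independent of all the contents. Moreover, $Z^j$ is null and independent of the other contents. Conditioning on the other contents and applying (O2) gives $\E_{j-2}\phi_j\le\zeta$. Therefore $\delta_L\le L\zeta$.

Under $\PP_{L-1}$, the pointer $p_{L+1}$ is independent of the record, so the guess is correct with probability $1/2$. Whether it is correct is determined by $V_L$, and the lemma follows.
\end{proof}

In each application we will have $\zeta\le1/(20L)$, so the probability in Lemma~\ref{lem:chain} is at most $0.55$.

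\section{Lower Bounds for the WBP}\label{sec:wbp}

For each layout we give an opaque link, and then an instance whose optimal value reveals the parity of $p_{L+1}$.

\subsection{The Support Layout}\label{sec:support}

The content of a link is a function $\pi:[N]\to[N]$. The null law is uniform, and $\nu_{p,q}$ is the null law conditioned on $\pi(p)=q$. A request is any function of $\pi$ with values in $\{0,1\}^S$.

\begin{lemma}\label{lem:link1}
This link is $\sqrt{LS/N}$-opaque.
\end{lemma}

\begin{proof}
Here $\Lambda_{p,q}(\tau)=N\,\nu(\pi(p)=q\mid\tau)$. Thus $N^{-1}\sum_q(1-\Lambda_{p,q}(\tau))_+$ is the total variation distance between the conditional law of $\pi(p)$ and the uniform law. By Pinsker's and Jensen's inequalities, its mean is at most $\sqrt{\mathrm I(\pi(p);\tau)/2}$. The values $\pi(p)$ are independent, so $\sum_p\mathrm I(\pi(p);\tau)\le \mathrm H(\tau)\le LS$. Averaging over $p$ and using concavity of the square root gives (O2).
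\end{proof}

Let $L$ be even, and put $\mu=1/(L+2)$ and $B=\lceil64\mu^{-2}\ln N\rceil$. By Hoeffding's inequality and a union bound, there are words $\chi_1,\dots,\chi_N\in\{\pm1\}^B$ with
\begin{equation}\label{eq:code}
|\langle\chi_p,\chi_q\rangle|\le\mu B/4\qquad(p\ne q).
\end{equation}
We fix them and make them public.

The instance has \emph{levels} $0,1,\dots,L+1$, counted modulo $L+2$. There are $T=2B$ distributions, indexed by $t=(r,\iota)\in[B]\times\{0,1\}$. Distribution $(r,\iota)$ has two atoms $(\ell,+1)$ and $(\ell,-1)$ for each level $\ell$ of parity $\iota$. Each of these $L+2$ atoms has mass $\mu$.

Each point $i$ has a level $\ell$, a \emph{tail} word $\alpha_i$ and a \emph{head} word $\alpha'_i$ in $\{\pm1\}^B$. Given the contents $\pi_1,\dots,\pi_L$ of the chain, the points are as follows.
\begin{center}
\begin{tabular}{llll}
\toprule
Point & Level & Tail & Head\\
\midrule
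source & $0$ & $-\one$ & $\chi_1$\\
$(\ell,p)$ for $\ell\in[L]$, $p\in[N]$ & $\ell$ & $-\chi_p$ & $\chi_{\pi_\ell(p)}$\\
$(L+1,p)$ for $p\in[N]$ & $L+1$ & $-(-1)^p\chi_p$ & $\one$\\
\bottomrule
\end{tabular}
\end{center}
In distribution $t=(r,\iota)$, a point $i$ of level $\ell$ has exactly one free atom $j_t(i)$. It is $(\ell,\alpha_i(r))$ if $\ell$ has parity $\iota$, and $(\ell+1,\alpha_i'(r))$ otherwise. All other costs are $1$.

\begin{lemma}\label{lem:gap1}
If $p_{L+1}$ is even, then $\OPT=0$. If $p_{L+1}$ is odd, then $\OPT\ge1/(16L)$.
\end{lemma}

\begin{proof}
Suppose that $p_{L+1}$ is even. Put mass $\mu$ on the source and on each point $(\ell,p_\ell)$, $1\le\ell\le L+1$. At every level, the head of the chosen point of the preceding level is the negative of the tail of the chosen point of that level. So if every point sends its mass to its free atom, every atom receives exactly $\mu$.

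Suppose that $p_{L+1}$ is odd. Define potentials $v^t$ on the atoms of distribution $t=(r,\iota)$ by
\[
v^t(\ell,s)=s\,\chi_{p_\ell}(r)\quad(1\le\ell\le L+1),\qquad v^t(0,-1)=-1,\qquad v^t(0,+1)=0 .
\]
They lie in $[-1,1]$, so $v^t(j_t(i))-v^t(j)\le2C^t_{ij}$ for all $i$ and $j$. Hence, for every $a\in\Delta_m$,
\[
2W_t(a)\ge\sum_i a_i\,v^t(j_t(i))-\langle a^t,v^t\rangle .
\]
The last inner product is $-\mu$ for $\iota=0$ and $0$ for $\iota=1$. Put $f(i)=B^{-1}\sum_t v^t(j_t(i))$. Summing over $t$ and dividing by $B$ gives
\begin{equation}\label{eq:dual1}
\frac4T\sum_tW_t(a)\ge\sum_ia_if(i)+\mu .
\end{equation}
For the source, $f=-1+1=0$. For $\ell\in[L]$,
\[
Bf(\ell,p)=\langle\chi_{\pi_\ell(p)},\chi_{p_{\ell+1}}\rangle-\langle\chi_p,\chi_{p_\ell}\rangle .
\]
This is $0$ if $p=p_\ell$, and by \eqref{eq:code} it is at least $-\mu B/2$ otherwise. Finally, $Bf(L+1,p)=-(-1)^p\langle\chi_p,\chi_{p_{L+1}}\rangle$. This is $B$ if $p=p_{L+1}$, and it is at least $-\mu B/4$ otherwise. Thus $f\ge-\mu/2$ everywhere, and \eqref{eq:dual1} gives $\OPT\ge\mu/8\ge1/(16L)$.
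\end{proof}

\begin{theorem}\label{thm:support}
Let $L,N\ge2$ be even, and let $\eps=1/(40L)$. There is a family of instances of the WBP in the support layout with
\[
m=(L+1)N+1,\qquad m_t=L+2,\qquad T=O(L^2\log N),
\]
on which every $\eps$-accurate algorithm with $S\le N/(400L^3)$ makes at least $L$ sweeps.
\end{theorem}

\begin{proof}
Give the points of level $\ell\in[L]$ to processor $\ell$. The remaining points have public rows and may be given to any processor. Let the processors speak in the order $L,\dots,1$. Then a sweep is a round of the chain, and the link is $1/(20L)$-opaque by Lemma~\ref{lem:link1}. By Lemma~\ref{lem:gap1}, an $\eps$-accurate algorithm finds the parity of $p_{L+1}$ with probability at least $2/3$. Lemma~\ref{lem:chain} excludes this if it makes fewer than $L$ sweeps.
\end{proof}

\begin{remark}
The theorem says that $\Omega(1/\eps)$ sweeps are needed unless $S=\Omega(\eps^4m)$, on instances with $\sum_tm_t=O(\eps^{-3}\log m)$. Take $N$ to be a large fixed power of $L$. Then the messages may have size any prescribed polynomial in $\sum_t m_t$, enough for a full Newton matrix in the column multipliers. For these sizes, Proposition~\ref{prop:upper} gives $O(\eps^{-1}\log(1/\eps))$ sweeps, so the bound is tight up to one logarithm.

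The hard instances have $m$ much larger than $m_t$. Splitting each atom into identical copies makes $m_t=\Theta(m)$. The bound then persists for every method that sends one number per atom and treats identical atoms identically, since its messages can be compressed.
\end{remark}

\subsection{The Sample Layout}\label{sec:sample}

Now a processor may send vectors indexed by all the points, and much more. We therefore spread each pointer over many processors. Put $\beta=1/(8L)$ and $B=\lceil24L\ln(100LN)\rceil$.

The content of a link is a list of $B$ matrices $Z_1,\dots,Z_B\in\{0,1\}^{N\times N}$. Under the null law, all entries are independent and equal $1$ with probability $\beta$. The law $\nu_{p,q}$ is the null law conditioned on $Z_r(p,q)=1$ for every $r$. A request produces $B$ strings of $S$ bits in turn. The $r$-th string is a function of $Z_r$ and of the preceding strings.

\begin{lemma}\label{lem:link2}
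This link is $(4LB\sqrt S/N)$-opaque.
\end{lemma}

\begin{proof}
The set $K_\tau$ is a product over $r$, so the matrices $Z_r$ remain independent given $\tau$. With $\theta_{rpq}=\nu(Z_r(p,q)=1\mid\tau)$ we obtain $\Lambda_{p,q}=\prod_r(\theta_{rpq}/\beta)$. Hence
\[
(1-\Lambda_{p,q})_+\le\sum_r(1-\theta_{rpq}/\beta)_+ .
\]
For $\theta\le\beta$, the relative entropy of the Bernoulli law with mean $\theta$ with respect to the one with mean $\beta$ is at least $(\beta-\theta)^2/(2\beta)$. Therefore
\[
\sum_{r,p,q}\E(1-\theta_{rpq}/\beta)_+^2\le\frac2\beta\sum_{r,p,q}\mathrm I(Z_r(p,q);\tau)\le\frac2\beta\,LBS=16L^2BS .
\]
By the Cauchy--Schwarz inequality, the left side of (O2) is at most $N^{-2}\sqrt{BN^2\cdot16L^2BS}$.
\end{proof}

Let $Z^\ell_r$ denote the matrices of link $\ell$, and put $\mu=1/(LN+1)$. The instance has a point $P^1_1$. For $2\le\ell\le L+1$ and $p\in[N]$ it has points $P^\ell_p$ and $\bar P^\ell_p$, except that $P^{L+1}_p$ is omitted for odd $p$. There are $T=LB+1$ distributions.
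\begin{enumerate}
\item Distribution $0$ has the atom $(1,1)$ and the atoms $(\ell,p)$ for $2\le\ell\le L+1$ and $p\in[N]$. Each has mass $\mu$. The atom $(\ell,p)$ is free for $P^\ell_p$ and $\bar P^\ell_p$.
\item Distribution $(\ell,r)\in[L]\times[B]$ has atoms $q\in[N]$ of mass $\mu$ and one atom $*$ of mass $1-N\mu$. The atom $q$ is free for $\bar P^{\ell+1}_q$ and for each $P^\ell_p$ with $Z^\ell_r(p,q)=1$. The atom $*$ is free for all points that are not of the form $P^\ell_p$ or $\bar P^{\ell+1}_q$.
\end{enumerate}
All other costs are $1$. By the Chernoff bound, with probability at least $1-LNe^{-\beta B/3}\ge0.99$,
\begin{equation}\label{eq:sparse}
\sum_rZ^\ell_r(p_\ell,q)\le2\beta B\qquad\text{for all }\ell\in[L]\text{ and all }q\ne p_{\ell+1}.
\end{equation}

\begin{lemma}\label{lem:gap2}
If $p_{L+1}$ is even, then $\OPT=0$. If $p_{L+1}$ is odd and \eqref{eq:sparse} holds, then $\OPT\ge\mu/(5LT)$.
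\end{lemma}

\begin{proof}
In the even case, put mass $\mu$ on each $P^\ell_{p_\ell}$ and on each $\bar P^\ell_q$ with $q\ne p_\ell$. Distribution $0$ is matched at no cost. In distribution $(\ell,r)$, send $P^\ell_{p_\ell}$ to the atom $p_{\ell+1}$, send each $\bar P^{\ell+1}_q$ to $q$, and send the remaining mass to $*$. This also costs nothing.

In the odd case, fix $a\in\Delta_m$ and let $\eta=\max_tW_t(a)$. It suffices to show that $\eta\ge\mu/(4L+2)$, so suppose otherwise. Write $f_\ell(p)=a(P^\ell_p)$ and $\bar f_\ell(p)=a(\bar P^\ell_p)$, with value $0$ for points that do not exist. Extend these functions additively to sets. Apply \eqref{eq:hall} in distribution $0$ to a set of atoms and to its complement. This gives
\begin{equation}\label{eq:pub}
|f_1(1)-\mu|\le\eta,\qquad\bigl|f_\ell(J)+\bar f_\ell(J)-\mu|J|\bigr|\le\eta\quad(\ell\ge2,\ J\subseteq[N]).
\end{equation}
Applying \eqref{eq:hall} in distribution $(\ell,r)$ to the atom $*$ gives $f_\ell([N])+\bar f_{\ell+1}([N])\ge N\mu-\eta$. Together with \eqref{eq:pub}, this yields $f_{\ell+1}([N])\le f_\ell([N])+2\eta$. Thus $f_\ell([N])\le\mu+(2L+1)\eta\le2\mu$ for every $\ell$.

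Next let $J=\{q:Z^\ell_r(p_\ell,q)=1\}$. Apply \eqref{eq:hall} to the point $P^\ell_{p_\ell}$ together with the points $\bar P^{\ell+1}_q$, $q\in J$. This gives $f_\ell(p_\ell)+\bar f_{\ell+1}(J)\le\mu|J|+\eta$. By \eqref{eq:pub}, $f_\ell(p_\ell)\le f_{\ell+1}(J)+2\eta$. Averaging over $r$ and using \eqref{eq:sparse},
\[
f_\ell(p_\ell)\le f_{\ell+1}(p_{\ell+1})+4\beta\mu+2\eta .
\]
Sum this over $\ell\in[L]$ and use $f_{L+1}(p_{L+1})=0$. We get $\mu-\eta\le\mu/2+2L\eta$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:sample}
Let $N\ge L\ge2$ with $N$ even. There is a family of instances of the WBP in the sample layout with $m_t\le m\le2LN+1$ and $T=O(L^2\log N)$, and an accuracy $\eps=\Theta(1/(L^4N\log N))$, such that every $\eps$-accurate algorithm with fewer than $L$ sweeps has
\[
S=\Omega\bigl(N^2/(L^6\log^2N)\bigr).
\]
\end{theorem}

\begin{proof}
Take $\eps=\mu/(12LT)$. Let the processors of link $L$ speak first, then those of link $L-1$, and so on. The data of distribution $0$ are public, so a sweep is a round of the chain. By Lemma~\ref{lem:gap2}, the algorithm finds the parity of $p_{L+1}$ with probability at least $0.99\cdot2/3>0.55$. By Lemmas~\ref{lem:chain} and~\ref{lem:link2}, this forces $4LB\sqrt S/N>1/(20L)$.
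\end{proof}

\begin{corollary}\label{cor:sample}
Fix $\delta\in(0,1]$. There are arbitrarily small $\eps$, and instances of size polynomial in $1/\eps$ with $m_t\le m$, on which every $\eps$-accurate algorithm in the sample layout with $S\le m^{2-\delta}$ makes at least $\eps^{-\delta/14}$ sweeps.
\end{corollary}

\begin{proof}
Take $L$ large and $N=2\lceil L^{9/\delta}\rceil$. Then $m^{2-\delta}=O(N^2/L^7)$, which is below the bound of Theorem~\ref{thm:sample}. Also $1/\eps\le L^{14/\delta}$.
\end{proof}

\begin{remark}
Both theorems hold for $p$-Wasserstein barycenters on a finite metric space, for every $p\ge1$. Put distance $1$ between each point and its free atoms, and distance $2$ between all other pairs. This is a metric. After division by $2^p$ the costs are $2^{-p}+(1-2^{-p})C^t_{ij}$, so the gaps shrink by a factor of at most $2$.
\end{remark}

\section{A Lower Bound for Box-Simplex Games}\label{sec:game}

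A matrix-vector product reports one exact real number for every row and every column. Counting bits is therefore of no use here, and we need a different link. Throughout this section $L$ is larger than a suitable absolute constant, and
\[
\gamma=\frac1{100L},\quad \sigma=L^{-2},\quad M=L^{18},\quad d=M^3,\quad N=2M^5,\quad R=M^{32},\quad \kappa=\Bigl(1-\frac1M\Bigr)^M .
\]
Note that $1/4\le\kappa<1$. We have not optimized the exponents.

\subsection{The Hard Instances}

Let $\rho$ be the law on $\{0,1\}^d$ whose coordinates are independent and equal $1$ with probability $1/M$. For each $q\in[N]$, let $\mathcal C_q$ be a list of $R$ independent samples from $\rho$. The lists are independent, and they are given to the algorithm.

The content of a link is a matrix $U\in\R^{N\times d}$ with rows
\begin{equation}\label{eq:rows}
u_p=w_p+\tfrac\gamma2\one+\sigma g_p,\qquad w_p=c_{p,1}+\dots+c_{p,M},
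\end{equation}
where the $g_p$ are independent standard Gaussian vectors. Under the null law, all the \emph{summands} $c_{p,r}$ are independent samples from $\rho$. Under $\nu_{p,q}$, the summands of row $p$ are instead drawn independently and uniformly from $\mathcal C_q$. A request is a pair $(x,y)\in\R^d\times\R^N$, and its answer is $(Ux,U^\top y)$.

Let $U^1,\dots,U^L$ be the contents of the chain. The variables of the game are $x^\ell\in[-1,1]^d$ for $\ell\in[L]$ and $z^\ell\in[-1,1]^N$ for $\ell\in[L+1]$. Consider the affine functions
\begin{align}
&\kappa-z^1_1, \label{eq:ra}\\
&z^\ell_p-\tfrac1d\langle u^\ell_p,x^\ell\rangle &&(\ell\in[L],\ p\in[N]), \label{eq:rb}\\
&\tfrac Md\langle c,x^\ell\rangle-z^{\ell+1}_q &&(\ell\in[L],\ q\in[N],\ c\in\mathcal C_q), \label{eq:rc}\\
&z^{L+1}_q &&(q\in[N]\text{ odd}). \label{eq:rd}
\end{align}
Divided by $3$, they are the rows of $Ax-b$ in \eqref{eq:game}, and we take $h=0$. Only the rows \eqref{eq:rb} are hidden, and $b$ is fixed.

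\begin{lemma}\label{lem:gap3}
With probability at least $0.99$ over the lists and the chain, the following hold. Every $U^\ell$ is nonnegative, and every row of $A$ has $\ell_1$ norm at most $1$. If $p_{L+1}$ is even, then $3\val\le0.02/L$. If $p_{L+1}$ is odd, then $3\val\ge0.08/L$.
\end{lemma}

\begin{proof}
Call row $p_\ell$ of $U^\ell$ \emph{active}. Define $\bar x^\ell\in[-1,1]^d$ by $\bar x^\ell_j=\kappa$ if the $j$-th entry of $w^\ell_{p_\ell}$ is positive, and $\bar x^\ell_j=\kappa-1$ otherwise. We claim that the following events hold together with probability $1-o(1)$.
\begin{enumerate}
\item[(a)] All entries of $u^\ell_p-w^\ell_p$ lie in $[0,\gamma]$.
\item[(b)] Every list entry and every summand $c$ satisfies $\frac Md\|c\|_1\le1+\gamma$.
\item[(c)] For each $\ell$, the number $\frac Md\langle c,\bar x^\ell\rangle$ is within $\gamma$ of $\kappa$ if $c$ is a summand of the active row. It is within $\gamma$ of $0$ if $c$ is a summand of another row of $U^\ell$, or a list entry not drawn for the active row of $U^\ell$.
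\end{enumerate}
Event (a) fails only if one of $L^{O(1)}$ standard Gaussians exceeds $L/200$ in absolute value. With probability at least $1-LM^2/R$, no active row draws the same list position twice. Condition on the pointers and on such positions. For each $\ell$, the vectors in (c) are then independent samples from $\rho$. An entry of $w^\ell_{p_\ell}$ vanishes with probability $\kappa$, so $\E\bar x^\ell_j=0$. Hence $\E[Mc_j\bar x^\ell_j]=0$ when $c$ is not a summand of the active row. When it is, $c_j=1$ forces $\bar x^\ell_j=\kappa$, so $\E[Mc_j\bar x^\ell_j]=\kappa$. Each quantity in (b) and (c) is an average of $d$ independent terms in $[-M,M]$. By Hoeffding's inequality, it deviates from its mean by more than $\gamma$ with probability at most $2e^{-M\gamma^2/2}$. A union bound over $L^{O(1)}$ quantities proves the claim.

Assume (a)--(c). Then $U^\ell\ge0$, and the coefficients of each of \eqref{eq:ra}--\eqref{eq:rd} have $\ell_1$ norm at most $2+2\gamma\le3$. We will use
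\begin{equation}\label{eq:avg}
\Bigl|\frac1d\langle u^\ell_p,x\rangle-\frac1M\sum_{r=1}^M\frac Md\langle c^\ell_{p,r},x\rangle\Bigr|\le\gamma\qquad(x\in[-1,1]^d),
\end{equation}
which follows from (a).

If $p_{L+1}$ is even, take $x^\ell=\bar x^\ell$ and $z^\ell=\kappa e_{p_\ell}$. Then \eqref{eq:ra} and \eqref{eq:rd} vanish. By (c) and \eqref{eq:avg}, the functions \eqref{eq:rb} are at most $2\gamma$ and the functions \eqref{eq:rc} are at most $\gamma$. Hence $3\val\le2\gamma$.

If $p_{L+1}$ is odd, take any point at which all of \eqref{eq:ra}--\eqref{eq:rd} are at most $\upsilon$. The summands of the active row of $U^\ell$ belong to $\mathcal C_{p_{\ell+1}}$. Average \eqref{eq:rc} over them, and use \eqref{eq:avg} and \eqref{eq:rb}. This gives
\[
z^{\ell+1}_{p_{\ell+1}}\ge z^\ell_{p_\ell}-2\upsilon-\gamma .
\]
Also $z^1_{p_1}\ge\kappa-\upsilon$ and $z^{L+1}_{p_{L+1}}\le\upsilon$. Therefore $(2L+2)\upsilon\ge\kappa-L\gamma\ge0.24$, and $\upsilon\ge0.08/L$.
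\end{proof}

\subsection{Opacity of the Link}

We need only one property of the lists. Call a list \emph{representative} if, for every polynomial $f$ of degree at most $2$ on $\R^d$, the fraction of its entries with $f(c)>0$ is within $M^{-11}$ of $\rho(f>0)$.

\begin{lemma}\label{lem:rep}
With probability at least $0.99$, all the lists $\mathcal C_q$ are representative.
\end{lemma}

\begin{proof}
These polynomials form a vector space of dimension at most $3d^2$. So the sets $\{f>0\}$ have VC dimension at most $3d^2$. By Sauer's lemma, they cut out at most $(2^d+1)^{3d^2}\le e^{3M^9}$ subsets of $\{0,1\}^d$. For one subset and one list, Hoeffding's inequality bounds the failure probability by $2e^{-2RM^{-22}}=2e^{-2M^{10}}$. A union bound finishes the proof.
\end{proof}

Next we put strategies in a normal form. Split each request into a \emph{right step}, which asks for $Ux$, followed by a \emph{left step}, which asks for $U^\top y$. By Gram--Schmidt we may assume that the nonzero right vectors are orthonormal, and likewise the nonzero left vectors. Associate with the $i$-th step the subspace of $\R^{N\times d}$ given by
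\[
\begin{aligned}
V_i&=\{zx^\top: z\text{ is orthogonal to all earlier left vectors}\} &&\text{for a right step},\\
V_i&=\{yz^\top: z\text{ is orthogonal to all earlier right vectors}\} &&\text{for a left step}.
\end{aligned}
\]
There are at most $2L$ of these subspaces, and they are mutually orthogonal. Let $\Pi_i$ be the orthogonal projection onto $V_i$. Given the past, the answer at step $i$ is equivalent to the \emph{observation} $\Pi_iU$.

Suppose that $U=W+\sigma G$, where $W$ is fixed and $G$ is standard Gaussian. Projections of $G$ onto orthogonal subspaces are independent, and $V_i$ is determined by the earlier observations. By induction, given the past, $\Pi_iU$ is Gaussian on $V_i$ with mean $\Pi_iW$ and covariance $\sigma^2I$. Let $P_\circ$ be the law of the transcript for $W=0$, and let $\Pi=\sum_i\Pi_i$. For general $W$, the law of the transcript has density
\begin{equation}\label{eq:lr}
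\lambda_\tau(W)=\exp\Bigl(\frac{2\langle W,\Pi U\rangle-\|\Pi W\|^2}{2\sigma^2}\Bigr)
\end{equation}
with respect to $P_\circ$. Both $\Pi$ and $\Pi U$ are determined by $\tau$.

Call a strategy \emph{$p$-blind} if all its left vectors satisfy $|y_p|\le M^{-2}$. In the next two lemmas we fix $p$, a $p$-blind strategy and a matrix $W_0$. For $c\in\{0,1\}^d$, let $P_c$ be the law of the transcript when
\[
U=W_0+e_pc^\top+\sigma G .
\]
The first lemma says that, with high probability, the transcript reveals only $O(\log M)$ bits about $c$.

\begin{lemma}\label{lem:info}
Let $\Gamma=2M^9$. There are a probability measure $Q\ll P_\circ$ on transcripts and numbers $\eta_c\ge0$ with $\E_{c\sim\rho}\,\eta_c\le6M^{-2}$ such that
\[
P_c(F)\le\Gamma\,Q(F)+\eta_c\qquad\text{for every }c\text{ and every event }F.
\]
\end{lemma}

\begin{proof}
We annotate the transcript as follows. Just before a right step with vector $x$, we \emph{open} every coordinate $j$ with $|x_j|>L^{-4}$ and record the value $c_j$. The strategy ignores these annotations. At most $L\cdot L^8=\sqrt M$ coordinates are ever opened. Let $\hat c_i$ agree with $c$ on the coordinates opened before the $i$-th observation, and let it equal $1/M$ elsewhere.

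Let $\tilde P_c$ be the law of the annotated transcript. Let $\tilde Q_c$ be its law when the $i$-th observation is instead Gaussian on $V_i$ with mean $\Pi_i(W_0+e_p\hat c_i^\top)$ and covariance $\sigma^2I$. Put $\tilde Q=\E_{c\sim\rho}\tilde Q_c$. Write $\PP$ and $\QQ$ for the joint laws of $c\sim\rho$ and the annotated transcript in the two experiments.

Under $\tilde Q_c$, the transcript depends on $c$ only through the opened values. This has two consequences.
\begin{enumerate}
\item[(i)] Under $\QQ$, given the annotated past, the unopened coordinates are independent and equal $1$ with probability $1/M$.
\item[(ii)] At a transcript whose annotations agree with $c$, the density $d\tilde Q_c/d\tilde Q$ is the reciprocal of the $\rho$-probability of the opened values. If at most $7$ of these values equal $1$, the density is at most $M^7(1-1/M)^{-\sqrt M}\le2M^7$.
\end{enumerate}

Let $D_i=\Pi_i(e_p(c-\hat c_i)^\top)$ be the difference between the two conditional means. Call step $i$ \emph{bad} if, just before its observation, at least $8$ opened values equal $1$ or $\|D_i\|>L^{-3}$. Let $\mathcal B$ be the event that some step is bad. We first bound $\QQ(\mathcal B)$.

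By (i), the probability of opening at least $8$ ones is at most $(\sqrt M/M)^8=M^{-4}$. At a left step, $\|D_i\|\le|y_p|\sqrt d\le M^{-1/2}\le L^{-3}$. At a right step, $\|D_i\|\le|\langle c-\hat c_i,x\rangle|$. By (i), this inner product is conditionally a sum of independent centered terms. Each term is at most $L^{-4}$ in absolute value, and their total variance is at most $1/M$. By Bernstein's inequality, the sum exceeds $L^{-3}$ in absolute value with probability at most $2e^{-L/2}$. Hence
\[
\QQ(\mathcal B)\le M^{-4}+2Le^{-L/2}\le2M^{-4}.
\]

We now pass from $\QQ$ to $\PP$. The density $\mathcal L=d\tilde P_c/d\tilde Q_c$ is a product of Gaussian likelihood ratios, one for each step. Under $\QQ$, given $c$ and the past, the $i$-th factor has mean $1$ and second moment $\exp(\|D_i\|^2/\sigma^2)$. Let $\mathcal L^*$ be the product of the factors before the first bad step, or of all factors if no step is bad. Then
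\[
\E_\QQ(\mathcal L^*)^2\le\exp(2L\cdot L^{-6}/\sigma^2)\le e .
\]
Whether step $i$ is the first bad step is determined by $c$ and the earlier observations. Therefore
\[
\PP(\mathcal B)=\E_\QQ[\mathcal L^*;\mathcal B]\le\sqrt{2e}\,M^{-2},\qquad
\PP(\text{not }\mathcal B,\ \mathcal L>M^2)\le M^{-2}\,\E_\QQ(\mathcal L^*)^2\le eM^{-2}.
\]
Let $\eta_c$ be the $\tilde P_c$-probability that $\mathcal B$ occurs or $\mathcal L>M^2$. Then $\E\eta_c\le6M^{-2}$. Outside this event, (ii) gives $d\tilde P_c/d\tilde Q\le M^2\cdot2M^7=\Gamma$. So $\tilde P_c(F)\le\Gamma\tilde Q(F)+\eta_c$ for every event $F$.

Finally, let $Q$ be the image of $\tilde Q$ under deletion of the annotations. Its observations are mixtures of nondegenerate Gaussians on the subspaces $V_i$, so $Q\ll P_\circ$.
\end{proof}

The second lemma shows that a summand from $\rho$ can be replaced by a summand from a list. It holds even though the strategy may depend on the list.

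\begin{lemma}\label{lem:replace}
If $\mathcal C$ is representative, then $\TV(\E_{c\sim\rho}P_c,\ \E_{c\sim\mathcal C}P_c)\le8M^{-2}$.
\end{lemma}

\begin{proof}
Let $\psi=dQ/dP_\circ$, with $Q$ from Lemma~\ref{lem:info}. Abbreviate $\lambda_\tau(W_0+e_pc^\top)$ to $\lambda_\tau(c)$. By \eqref{eq:lr}, $\log\lambda_\tau(c)$ is a polynomial of degree at most $2$ in $c$, for each $\tau$. So for every $z>0$, the set $\{c:\lambda_\tau(c)>z\}$ has the same probability under $\rho$ and $\mathcal C$ up to $M^{-11}$. Integrating over $0<z<\Gamma\psi(\tau)$ gives
\[
\E_{\mathcal C}\lambda_\tau\ \ge\ \E_{\mathcal C}\min\{\lambda_\tau,\Gamma\psi(\tau)\}\ \ge\ \E_\rho\min\{\lambda_\tau,\Gamma\psi(\tau)\}-\Gamma\psi(\tau)M^{-11}.
\]
Consequently,
\[
(\E_\rho\lambda_\tau-\E_{\mathcal C}\lambda_\tau)_+\le\E_\rho(\lambda_\tau-\Gamma\psi(\tau))_++\Gamma\psi(\tau)M^{-11}.
\]
Integrate with respect to $P_\circ$. The left side becomes the total variation distance in the statement. Lemma~\ref{lem:info}, applied to $F=\{\tau:\lambda_\tau(c)>\Gamma\psi(\tau)\}$, bounds the first term on the right by $\E\eta_c\le6M^{-2}$. The second term contributes $2M^{-2}$.
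\end{proof}

\begin{proposition}\label{prop:opaque}
If all the lists are representative, then the link \eqref{eq:rows} is $1/(20L)$-opaque.
\end{proposition}

\begin{proof}
Let $W$ be the matrix with rows $w_p+\frac\gamma2\one$. By \eqref{eq:lr}, condition (O1) holds with $\Lambda_{p,q}(\tau)=\E_{\nu_{p,q}}\lambda_\tau(W)/\E_\nu\lambda_\tau(W)$, where the expectations are over $W$ only.

Fix a strategy and a pair $(p,q)$. Stop the strategy just before its first left vector with $|y_p|>M^{-2}$, and let $E_p$ be the event that it is stopped. The stopped strategy is $p$-blind. Replace the $M$ summands of row $p$ one at a time by samples from $\mathcal C_q$. At each replacement, condition on all the other summands of all rows and apply Lemma~\ref{lem:replace}. The laws of the stopped transcript under $\nu$ and $\nu_{p,q}$ are therefore within $8/M$ in total variation.

For any event $F$ of the full transcript, $F\setminus E_p$ is an event of the stopped transcript. Hence
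\[
\nu(F)\le\nu(F\setminus E_p)+\nu(E_p)\le\nu_{p,q}(F)+8/M+\nu(E_p).
\]
So the two laws of the full transcript are within $8/M+\nu(E_p)$. A unit vector has at most $M^4$ entries larger than $M^{-2}$ in absolute value, and thus $\sum_p\nu(E_p)\le LM^4$. The average in (O2) is at most $8/M+LM^4/N\le1/(20L)$.
\end{proof}

\subsection{Query Complexity}

We can now prove the lower bound.

\begin{theorem}\label{thm:game}
There is an absolute constant $\eps_0>0$ with the following property. For every $\eps\le\eps_0$ there are dimensions $k,n\le\eps^{-O(1)}$ and a vector $b\in[-1,1]^k$ such that every randomized algorithm that is $\eps$-accurate on the games \eqref{eq:game} with this $b$ and $h=0$ makes at least $\lfloor1/(200\eps)\rfloor$ queries in the worst case.
\end{theorem}

\begin{proof}
Let $L=\lfloor1/(200\eps)\rfloor$, and suppose that an algorithm makes at most $L-1$ queries. Run it on the random game \eqref{eq:ra}--\eqref{eq:rd}. The products with $A$ and $A^\top$ can be computed from the lists and one request to each link. When every $U^\ell$ is nonnegative, the same requests give the products with $|A|$ and $|A|^\top$. We always answer as if this were the case, and we stop after $L-1$ queries. This defines an algorithm for the chain with at most $L-1$ rounds.

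On the event of Lemma~\ref{lem:gap3}, the simulation is faithful and the game is normalized. The two possible ranges of $\val$ are at distance at least $0.02/L>2\eps$. So we can guess the parity of $p_{L+1}$ with probability at least $0.99\cdot2/3=0.66$. On the other hand, condition on the lists and apply Lemma~\ref{lem:rep}, Proposition~\ref{prop:opaque} and Lemma~\ref{lem:chain}. They show that this probability is at most $0.01+0.55$, a contradiction.
\end{proof}

\begin{remark}
Together with Theorem~\ref{thm:jt}, this places the query complexity of box-simplex games of polynomial dimension between $\Omega(1/\eps)$ and $O(\eps^{-1}\log(1/\eps))$.

The lower bound also holds for the $\ell_\infty$ regression problem $\min_{\|x\|_\infty\le1}\|Ax-b\|_\infty$. Indeed, add $1+s_i$ to the $i$-th row of our instance, with a new variable $s_i\in[-1,1]$, and divide by $2$. Each entry of $Ax-b$ lies in $[-2,2]$, so the regression value is $\frac12(\val)_+$.
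\end{remark}

\section{Concluding Remark}\label{sec:concl}

The rate $1/\eps$ shared by HPR and area convexity is optimal, up to a logarithm, in two settings. One is the WBP with the barycenter support divided among processors. The other is the class of box-simplex games accessed through matrix-vector products. A faster method must leave these models, for example by reading the cost matrices selectively, or must use more structure than bounded costs.

Several questions remain open. In the sample layout our exponent is far from $1$, and we do not know the true one. Our instances use many distributions, so they say nothing about optimal transport between two. The sharp bound is proved for general metric costs, and it may fail for squared Euclidean costs. Finally, it would be interesting to decide whether the factor $\log k$ in Theorem~\ref{thm:jt} is necessary.

\appendix
\section{The Proof of Proposition~\ref{prop:upper}}\label{app:upper}

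\begin{proof}
We begin with HPR. An iteration consists of entrywise operations, products with the constraint matrix and its transpose, and one linear system. \citet[Section~2.2]{zhang} solve this system in closed form.

In the support layout, the processor holding point $i$ stores the variables, slacks and multipliers indexed by $i$. The other $\sum_tm_t+1$ multipliers are shared. The only nonlocal quantities are the column sums of the plans, the sum of the $a_i$, and $O(T)$ sums over $i$ in the closed-form solution. In the sample layout, processor $t$ stores everything indexed by $t$, and the remaining $O(m)$ numbers are shared. The only nonlocal quantities are $O(1)$ weighted sums over $t$ of vectors of length at most $m$. In both layouts, each group of sums is obtained in one sweep by broadcasting partial sums. This proves the first statement.

For the second statement, let $Y=(Y^t_{ij})$ range over the simplex of all triples $(t,i,j)$. Put $a(Y)=\sum_tY^t\one\in\Delta_m$ and
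\[
\Phi(Y)=\sum_t\Bigl(\langle C^t,Y^t\rangle+\|Y^t\one-\omega_ta(Y)\|_1+\|(Y^t)^\top\one-\omega_ta^t\|_1\Bigr).
\]
Taking $Y^t=\omega_tX^t$ for optimal plans $X^t$ shows that $\min\Phi\le\OPT$.

Conversely, fix $Y$. The problem defining $W_t(a(Y))$ has optimal dual potentials $u,v$ with $u_i+v_j\le C^t_{ij}$ and entries in $[-1,1]$. To see this, replace $u$ and $v$ in turn by their $c$-transforms and shift them so that $\max_jv_j=0$. Now $\langle C^t,Y^t\rangle\ge\langle u,Y^t\one\rangle+\langle v,(Y^t)^\top\one\rangle$, so the $t$-th term of $\Phi(Y)$ is at least $\omega_tW_t(a(Y))$. Hence $\min\Phi=\OPT$.

Write each $\ell_1$ norm as a maximum over a cube, with variables $u^t\in[-1,1]^m$ and $v^t\in[-1,1]^{m_t}$. Up to sign and a factor of $3$, minimizing $\Phi$ is then a game of the form \eqref{eq:game}. Its row $(t,i,j)$ is
\[
u^t_i+v^t_j-\sum_{t'}\omega_{t'}u^{t'}_i ,
\]
which has $\ell_1$ norm at most $3$. Apart from its queries, the algorithm of Theorem~\ref{thm:jt} performs only entrywise operations and normalizations of $Y$.

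Store each variable with the processor that holds its index, as above. In the support layout, a query needs only the column sums of the $Y^t$. In the sample layout, it needs only $O(1)$ weighted sums over $t$ of vectors of length $m$. Evaluating $\Phi$ at the final iterate takes $O(1)$ further sweeps and gives $\OPT$ to within $\eps$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem[Agueh and Carlier(2011)]{agueh}
M.~Agueh and G.~Carlier. Barycenters in the Wasserstein space. \emph{SIAM J. Math. Anal.}, 43(2), 2011.

\bibitem[Anderes et~al.(2016)]{anderes}
E.~Anderes, S.~Borgwardt, and J.~Miller. Discrete Wasserstein barycenters: optimal transport for discrete data. \emph{Math. Methods Oper. Res.}, 84, 2016.

\bibitem[Assadi et~al.(2019a)]{ack}
S.~Assadi, Y.~Chen, and S.~Khanna. Polynomial pass lower bounds for graph streaming algorithms. In \emph{STOC}, 2019.

\bibitem[Assadi et~al.(2019b)]{akz}
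S.~Assadi, N.~Karpov, and Q.~Zhang. Distributed and streaming linear programming in low dimensions. In \emph{PODS}, 2019.

\bibitem[Assadi et~al.(2022)]{ajjst}
S.~Assadi, A.~Jambulapati, Y.~Jin, A.~Sidford, and K.~Tian. Semi-streaming bipartite matching in fewer passes and optimal space. In \emph{SODA}, 2022.

\bibitem[Assadi and Sundaresan(2023)]{assadi23}
S.~Assadi and J.~Sundaresan. Hidden permutations to the rescue: multi-pass streaming lower bounds for approximate matchings. In \emph{FOCS}, 2023.

\bibitem[Bar-Yossef et~al.(2004)]{bjks}
Z.~Bar-Yossef, T.~S. Jayram, R.~Kumar, and D.~Sivakumar. An information statistics approach to data stream and communication complexity. \emph{J. Comput. Syst. Sci.}, 68(4), 2004.

\bibitem[Benamou et~al.(2015)]{benamou}
J.-D. Benamou, G.~Carlier, M.~Cuturi, L.~Nenna, and G.~Peyr\'e. Iterative Bregman projections for regularized transportation problems. \emph{SIAM J. Sci. Comput.}, 37(2), 2015.

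\bibitem[Dvinskikh and Tiapkin(2021)]{dvinskikh}
D.~Dvinskikh and D.~Tiapkin. Improved complexity bounds in Wasserstein barycenter problem. In \emph{AISTATS}, 2021.

\bibitem[Han and Verd\'u(1993)]{han}
T.~S. Han and S.~Verd\'u. Approximation theory of output statistics. \emph{IEEE Trans. Inf. Theory}, 39(3), 1993.

\bibitem[Jambulapati and Tian(2023)]{jt}
A.~Jambulapati and K.~Tian. Revisiting area convexity: faster box-simplex games and spectrahedral generalizations. In \emph{NeurIPS}, 2023. arXiv:2303.15627.

\bibitem[Karmarkar et~al.(2025)]{kos25}
I.~Karmarkar, L.~O'Carroll, and A.~Sidford. Solving zero-sum games with fewer matrix-vector products. In \emph{FOCS}, 2025.

\bibitem[Karmarkar et~al.(2026)]{kos26}
I.~Karmarkar, L.~O'Carroll, and A.~Sidford. Solving matrix games with near-optimal matvec complexity. arXiv:2601.02347, 2026.

\bibitem[Kornowski and Shamir(2025)]{kornowski}
G.~Kornowski and O.~Shamir. The oracle complexity of simplex-based matrix games. In \emph{COLT}, 2025, and its extended arXiv version.

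\bibitem[Kroshnin et~al.(2019)]{kroshnin}
A.~Kroshnin, N.~Tupitsa, D.~Dvinskikh, P.~Dvurechensky, A.~Gasnikov, and C.~Uribe. On the complexity of approximating Wasserstein barycenters. In \emph{ICML}, 2019.

\bibitem[Lin et~al.(2020)]{lin}
T.~Lin, N.~Ho, X.~Chen, M.~Cuturi, and M.~I. Jordan. Fixed-support Wasserstein barycenters: computational hardness and fast algorithm. In \emph{NeurIPS}, 2020.

\bibitem[Nemirovski(1992)]{nem92}
A.~Nemirovski. Information-based complexity of linear operator equations. \emph{J. Complexity}, 8(2), 1992.

\bibitem[Nemirovski(1994)]{nem94}
A.~Nemirovski. On parallel complexity of nonsmooth convex optimization. \emph{J. Complexity}, 10(4), 1994.

\bibitem[Nemirovski(2004)]{nem04}
A.~Nemirovski. Prox-method with rate of convergence $O(1/t)$ for variational inequalities with Lipschitz continuous monotone operators and smooth convex-concave saddle point problems. \emph{SIAM J. Optim.}, 15(1), 2004.

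\bibitem[Nisan and Wigderson(1993)]{nw}
N.~Nisan and A.~Wigderson. Rounds in communication complexity revisited. \emph{SIAM J. Comput.}, 22(1), 1993.

\bibitem[Ouyang and Xu(2021)]{ouyang}
Y.~Ouyang and Y.~Xu. Lower complexity bounds of first-order methods for convex-concave bilinear saddle-point problems. \emph{Math. Program.}, 185, 2021.

\bibitem[Peyr\'e and Cuturi(2019)]{peyre}
G.~Peyr\'e and M.~Cuturi. Computational optimal transport. \emph{Found. Trends Mach. Learn.}, 11, 2019.

\bibitem[Sherman(2017)]{sherman}
J.~Sherman. Area-convexity, $\ell_\infty$ regularization, and undirected multicommodity flow. In \emph{STOC}, 2017.

\bibitem[Simchowitz et~al.(2018)]{simchowitz}
M.~Simchowitz, A.~El~Alaoui, and B.~Recht. Tight query complexity lower bounds for PCA via finite sample deformed Wigner law. In \emph{STOC}, 2018.

\bibitem[Uribe et~al.(2018)]{uribe}
C.~Uribe, D.~Dvinskikh, P.~Dvurechensky, A.~Gasnikov, and A.~Nedi\'c. Distributed computation of Wasserstein barycenters over networks. In \emph{IEEE CDC}, 2018.

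\bibitem[Yang et~al.(2021)]{yang}
L.~Yang, J.~Li, D.~Sun, and K.-C. Toh. A fast globally linearly convergent algorithm for the computation of Wasserstein barycenters. \emph{J. Mach. Learn. Res.}, 22, 2021.

\bibitem[Yehudayoff(2020)]{yehudayoff}
A.~Yehudayoff. Pointer chasing via triangular discrimination. \emph{Combin. Probab. Comput.}, 29(4), 2020.

\bibitem[Zhang et~al.(2022)]{zhang}
G.~Zhang, Y.~Yuan, and D.~Sun. An efficient HPR algorithm for the Wasserstein barycenter problem with $O(\mathrm{Dim(P)}/\varepsilon)$ computational complexity. arXiv:2211.14881, 2022.

\end{thebibliography}

\end{document}
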